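\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Bounded Cohomology and Unitary Representations\\ of Tarski Monsters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
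We construct a torsion-free simple group with property (T), all of whose proper subgroups are cyclic, whose bounded cohomology vanishes in every positive degree with coefficients in every unitary representation, and more generally in every reflexive or separable dual Banach module. The group is a quotient of every non-cyclic torsion-free hyperbolic group, and the vanishing is generic among limits of such groups. To our knowledge, these are the first finitely generated non-amenable groups for which vanishing in all degrees with these coefficients does not come from commuting subgroups.
\end{abstract}

\section{Introduction}

In this paper, we show that a limit of hyperbolic groups can have no bounded cohomology at all with unitary coefficients, and that this is the typical behaviour of such limits. Our starting point is Zhao's computation of the continuous bounded cohomology of the automorphism group of a regular tree with irreducible unitary coefficients (\cite{Zha25}). Its basic tool is a flipping lemma: an automorphism that exchanges two entries of a tuple, and fixes everything else in sight, forces an alternating cochain to vanish. We show that it is enough to have such a symmetry \emph{in law}, and that symmetries in law can be created inside hyperbolic groups.

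Johnson proved that a group is amenable exactly when its bounded cohomology vanishes in positive degrees for all dual Banach modules (\cite{Joh72}). The modules that witness non-amenability in his theorem are very large, whereas applications to rigidity use unitary representations or other separable dual modules (\cite{Mon01}, \cite{MS06}). One would therefore like to know which groups are invisible to these smaller coefficients, and for what reason.

Monod found that lamplighter groups and Thompson's group $F$ are invisible in this sense (\cite{Mon22}). Campagnolo, Fournier-Facio, Lodha and Moraschini extended this to all groups with commuting cyclic conjugates, and deduced that it holds for every subgroup of the non-amenable Lodha--Moore group (\cite{CFLM23}). In these results, and in the other vanishing criteria surveyed in \cite{CFLM24}, the reason is that large subgroups commute with one another. Negative curvature works in the opposite direction. A non-elementary hyperbolic group has non-zero second bounded cohomology with real coefficients (\cite{EF97}) and with coefficients in its regular representation (\cite{MMS04}). For the higher degrees in the case of free groups, see \cite{JDP26}.

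We now state a rough version of our result. It is made precise in Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.

\begin{main}
There is a $2$-generated, torsion-free, simple group $\Gamma$ with property $(T)$, all of whose proper subgroups are cyclic, such that
$$\Hb^n(\Gamma,E)=0\qquad\text{for all }n\geq1$$
whenever $E$ is a unitary representation, a reflexive Banach module or a separable dual Banach module. Moreover, $\Gamma$ is a quotient of every non-cyclic torsion-free hyperbolic group.
\end{main}

The group $\Gamma$ is a \emph{Tarski monster}, and two of its elements commute only if they lie in a common cyclic subgroup. So the vanishing cannot be explained by amenability or by commuting subgroups. Since the proper subgroups are amenable, it holds for every subgroup of $\Gamma$. The hereditary examples of \cite{CFLM23} are locally indicable, and $\Gamma$ appears to be the first infinite one with property (T).

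\bigbreak
The property responsible for the vanishing is the following. A \textbf{random map} will always mean a map-valued random variable that takes only finitely many values.

\begin{defn}\label{def:shuffle}
Let $S$ be a non-empty finite subset of a group $H$, and let $y:S\to H$ be a random map. The group $H$ acts on maps $S\to H$ by multiplying their values on the left, and the orbit $[y]$ is called the \textbf{shape} of $y$.
\begin{enumerate}[nosep]
\item We say that $y$ is \textbf{stationary} if, whenever $g\in H$ and $F\subset S$ satisfy $gF\subset S$, the families $(y(gx))_{x\in F}$ and $(g\,y(x))_{x\in F}$ have the same law.
\item We say that $y$ is \textbf{exchangeable} if $[y\circ\rho]$ and $[y]$ have the same law for every permutation $\rho$ of $S$.
\end{enumerate}
A \textbf{shuffle} of $S$ in $H$ is a random map with both properties. A group has the \textbf{shuffle property} if each of its non-empty finite subsets has a shuffle in it.
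\end{defn}

Our coefficients will be the \textbf{Radon--Nikod\'ym modules}. These are the dual Banach modules that admit an injective, bounded, equivariant linear map into a Banach module with the Radon--Nikod\'ym property. All the modules in the Main Theorem are of this kind (see Section \ref{sec:coh}).

\begin{mainthm}\label{thm:A}
Let $\Gamma$ be an infinite group with the shuffle property. Then $\Hb^n(\Gamma,E)=0$ for all $n\geq1$ and all Radon--Nikod\'ym $\Gamma$-modules $E$. More precisely, every bounded alternating $n$-cocycle $c$ is the coboundary of a cochain of norm at most $n\norm{c}_\infty$.
\end{mainthm}

The hypothesis mentions neither a degree nor a module, and each instance of it involves only finitely many group elements. This makes it possible to impose it one finite set at a time. The next theorem does so without destroying negative curvature.

\begin{mainthm}\label{thm:B}
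Let $G$ be an infinite finitely generated group and let $S\subset G$ be a non-empty finite subset. Then $G$ embeds in a finitely generated group $H$ that is hyperbolic relative to $G$ and in which $S$ has a shuffle. If $G$ is torsion-free, then so is $H$.
\end{mainthm}

Alternating Theorem \ref{thm:B} with small cancellation quotients gives the groups of the Main Theorem.

\begin{mainthm}\label{thm:C}
Let $G$ be a non-cyclic torsion-free hyperbolic group and let $M\subset G$ be finite. There is a sequence of surjections $G=G_0\to G_1\to G_2\to\cdots$ of non-cyclic torsion-free hyperbolic groups whose direct limit $\Gamma$ satisfies the following.
\begin{enumerate}[nosep]
\item The map $G\to\Gamma$ is injective on $M$.
\item $\Gamma$ has the shuffle property.
\item $\Gamma$ is non-abelian, torsion-free and simple, and its proper subgroups are cyclic.
\item $\Gamma$ is a quotient of every non-cyclic torsion-free hyperbolic group.
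\end{enumerate}
\end{mainthm}

For $k\geq2$, let $\overline{\mathcal H}_k$ be the closure of the set of non-cyclic torsion-free hyperbolic groups in the space of groups marked by $k$ generators. It is shown in \cite{CFLM23} that the generic \emph{enumerated} group has no bounded cohomology with separable dual coefficients, because it has commuting cyclic conjugates. In $\overline{\mathcal H}_k$ all centralizers of non-trivial elements are abelian, and the same conclusion holds nevertheless.

\begin{mainthm}\label{thm:D}
The groups with the shuffle property form a dense $G_\delta$ subset of $\overline{\mathcal H}_k$. In particular, the generic group in $\overline{\mathcal H}_k$ has vanishing bounded cohomology in all positive degrees for all Radon--Nikod\'ym modules.
\end{mainthm}

We also show that the vanishing for separable dual modules passes from $\Gamma$ to every measure equivalent group, and that Shalom's theorem on finitely presented covers of Kazhdan groups has no analogue for Monod's property (TT) (Corollaries \ref{cor:ME} and \ref{cor:TT}). Our examples are not finitely presented, and we make no claim about their cohomological dimension.

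\bigbreak
We indicate where the ingredients come from. Lemma \ref{lem:flip} is modelled on Zhao's flipping lemma (\cite{Zha25}, Lemma 6.2). The use of martingale convergence is in the spirit of the boundary arguments in \cite{Kai03} and \cite{Mon22}. The proof of Theorem \ref{thm:B} combines Otto's finite groups without short coset cycles (\cite{Ott12}), which were designed for finite model theory, with the systolic geometry of Januszkiewicz and \'Swi\k{a}tkowski (\cite{JS06}). Systolic complexes of groups were used to build groups with strong fixed point properties in \cite{ABJ09}. Small cancellation was used to make stable commutator length vanish in \cite{Mur10}. The limiting procedure is that of Ol'shanskii (\cite{Ols93}), and groups satisfying items 1, 3 and 4 of Theorem \ref{thm:C} are obtained by known methods (see \cite{Min05}, \cite{MOW21}).

\medbreak
\noindent\textbf{Outline of the paper.} Section \ref{sec:prelim} contains elementary facts on shuffles and the results we need on systolic complexes. Section \ref{sec:coh} describes the cochains and the coefficients. Theorem \ref{thm:A} is proved in Section \ref{sec:A} and Theorem \ref{thm:B} in Section \ref{sec:B}, and these two sections are independent. Section \ref{sec:limits} proves Theorems \ref{thm:C} and \ref{thm:D}, the Main Theorem and the corollaries.

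\section{Notations and Preliminaries}\label{sec:prelim}

All groups are discrete. If $\sigma=(x_0,\dots,x_n)$ is a tuple and $y$ is a map, we write $y\sigma:=(y(x_0),\dots,y(x_n))$. For a group element $g$, the tuples $g\sigma$ and $\sigma g$ are defined entrywise.

\subsection{Shuffles}

\begin{ex}
The inclusion $S\to H$ is stationary, and a constant map is exchangeable. If $H$ is finite, then a uniformly distributed map $S\to H$ is a shuffle. The set $\{0,1\}$ has no shuffle in $\Z$, since stationarity gives $\EE(y(1)-y(0))=1$ and exchangeability gives $\EE(y(1)-y(0))=0$.
\end{ex}

\begin{lem}\label{lem:basic}
Let $S$ and $S'$ be non-empty finite subsets of a group $H$.
\begin{enumerate}[nosep]
\item The restriction of a shuffle of $S$ to a non-empty subset is a shuffle.
\item Let $f:H\to Q$ be a homomorphism that is injective on $SS^{-1}$. If $S$ has a shuffle in $H$, then $f(S)$ has a shuffle in $Q$.
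\item Let $y:S\to H$ and $y':S'\to H$ be independent stationary random maps, and suppose that $y$ takes values in $S'$. Then $y'\circ y$ is stationary.
\end{enumerate}
\end{lem}

\begin{proof}
The first item is clear, since a permutation of a subset extends to $S$.

For the second, let $y$ be a shuffle of $S$. The map $f$ is injective on $S$, so we may consider $f\circ y\circ(f|_S)^{-1}$, which is clearly exchangeable. Suppose that $q\in Q$ and a non-empty $F\subset S$ satisfy $qf(F)\subset f(S)$. For $x\in F$, let $x'\in S$ be the element with $f(x')=qf(x)$. All the elements $x'x^{-1}$ are sent to $q$, so they are equal to a single $g\in H$. Thus $gF\subset S$ and $f(g)=q$, and stationarity follows from that of $y$.

For the third, suppose that $F$ and $gF$ lie in $S$. The families $(y(gx))_{x\in F}$ and $(gy(x))_{x\in F}$ have the same law, so $gy(F)\subset S'$ almost surely. By independence, $(y'(y(gx)))_{x\in F}$ has the law of $(y'(gy(x)))_{x\in F}$. Conditioning on $y$ and applying the stationarity of $y'$ to the set $y(F)$, we see that this is the law of $(gy'(y(x)))_{x\in F}$.
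\end{proof}

\subsection{Systolic Complexes}

Simplicial complexes are assumed to be finite-dimensional, but not locally finite. We write $\Lk_Z(c)$ for the link of $c$ in $Z$. A complex is \textbf{flag} if every finite set of pairwise adjacent vertices is a simplex. It is \textbf{$k$-large} if it is flag and has no induced cycle of length $\ell$ with $4\leq\ell<k$. It is \textbf{$k$-systolic} if it is connected and simply connected and the links of all its non-empty simplices are $k$-large.

We will verify $7$-largeness through the following condition on a complex $Z$.
\begin{itemize}
\item[$(\ast)$] $Z$ is flag, and for every closed edge path $(x_j)_{j\in\Z/\ell}$ with $3\leq\ell\leq6$ there is an index $j$ such that $x_{j-1},x_j,x_{j+1}$ lie in a common simplex.
\end{itemize}

\begin{lem}\label{lem:star}
If $Z$ satisfies $(\ast)$, then $Z$ is $7$-large, and all links and all covering complexes of $Z$ satisfy $(\ast)$.
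\end{lem}

\begin{proof}
The first claim is immediate, and so is the claim on links, because links in a flag complex are full subcomplexes. In a covering, a simplex has a unique lift through a given lift $v$ of one of its vertices, and the neighbours of $v$ are determined by their images. To check flagness, project a set of pairwise adjacent vertices and lift the resulting simplex through one of them. For a closed path, project it, choose $j$ as in $(\ast)$, and lift the simplex through the $j$-th vertex.
\end{proof}

For complexes of groups, their local developments and their developments, we refer to \cite{BH99}, Chapter III.$\mathcal C$.

\begin{thm}\label{thm:JS}
\leavevmode
\begin{enumerate}[nosep]
\item \emph{(\cite{JS06}, Theorem 17.1)} A complex of groups over a connected simplicial complex is developable if the links in all its local developments are $6$-large.
\item \emph{(\cite{JS06}, Theorem 4.1)} A $6$-systolic complex is contractible.
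\item \emph{(\cite{JS06}, Theorem 2.1)} The $1$-skeleton of a $7$-systolic complex is Gromov hyperbolic.
\item \emph{(\cite{Che00}, Theorem 8.1)} The $1$-skeleton of a $6$-systolic complex contains no isometrically embedded cycle of length greater than $3$.
\end{enumerate}
\end{thm}

\section{Bounded Cohomology and Its Coefficients}\label{sec:coh}

A \textbf{Banach $\Gamma$-module} is a Banach space with an action of $\Gamma$ by linear isometries. It is \textbf{dual} if it is the dual of a Banach $\Gamma$-module, with the contragredient action. In that case $\Gamma$ acts by weak*-continuous operators.

The bounded cohomology $\Hb^*(\Gamma,E)$ is computed by the bounded equivariant maps $c:\Gamma^{n+1}\to E$, with the coboundary
$$dc(x_0,\dots,x_{n+1})=\sum_{j=0}^{n+1}(-1)^jc(x_0,\dots,\widehat{x_j},\dots,x_{n+1}).$$
Every class has an alternating representative (\cite{Fri17}, Section 4.10). Given $S\subset\Gamma$, a map $f:\Gamma\supset S\to\Gamma$ and a cochain $c$ of degree $n\geq1$, set
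$$h_fc(x_0,\dots,x_{n-1}):=\sum_{k=0}^{n-1}(-1)^kc\big(x_0,\dots,x_k,f(x_k),\dots,f(x_{n-1})\big)$$
for $x_0,\dots,x_{n-1}\in S$. If $dc=0$, the usual prism identity reads
\begin{equation}\label{eq:prism}
d(h_fc)(\sigma)=c(f\sigma)-c(\sigma)\qquad\text{for }\sigma\in S^{n+1}.
\end{equation}
We call a map $b:S^{n+1}\to E$ \textbf{partially equivariant} if $b(g\sigma)=gb(\sigma)$ whenever both $\sigma$ and $g\sigma$ lie in $S^{n+1}$.

We use the Radon--Nikod\'ym property only through the following facts.

\begin{thm}[\cite{DU77}, Sections III.3, IV.1 and V.2]\label{thm:RNP}
Reflexive spaces and separable dual spaces have the Radon--Nikod\'ym property. If $V$ has this property, then so does $L^2(\Omega,V)$ for every finite measure space $\Omega$, and every uniformly bounded $V$-valued martingale converges in $L^1$.
\end{thm}

In particular, unitary representations, reflexive modules and separable dual modules are Radon--Nikod\'ym modules.

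\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Throughout this section, $\Gamma$ is an infinite group with the shuffle property.

\subsection{Flipping in Law}

An exact flip would show that the value of an alternating cochain is zero. A flip in law shows that its mean is no larger than its mean deviation.

\begin{lem}\label{lem:flip}
For every non-empty finite $S\subset\Gamma$, there are a finite set $S'\subset\Gamma$ and a stationary random map $y:S\to S'$ with the following property. Let $V$ be a Banach $\Gamma$-module, let $n\geq1$, and let $f:(S')^{n+1}\to V$ be alternating and partially equivariant. Then for every $\sigma\in S^{n+1}$, the vector $u:=\EE f(y\sigma)$ satisfies
$$\norm{u}\leq\EE\norm{f(y\sigma)-u}.$$
\end{lem}

\begin{proof}
Choose $a\in\Gamma\setminus S^{-1}S$, so that $S$ and $Sa$ are disjoint. Let $z$ be a shuffle of $S\cup Sa$, and let $S'$ be a finite set containing all its possible values. The random maps $x\mapsto z(x)$ and $x\mapsto z(xa)$ on $S$ are both stationary, since left and right multiplication commute. Let $y$ be one of these two maps, chosen by a fair coin independent of $z$. Then $y$ is stationary.

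Let $\sigma=(x_0,\dots,x_n)$. If two entries coincide, then $f(y\sigma)=0$ and there is nothing to prove. Otherwise, put
$$A:=f(z\sigma),\qquad B:=f(z(\sigma a)),$$
so that $u=\frac12\EE(A+B)$. For a map $\zeta:S\cup Sa\to S'$, define
$$N(\zeta):=\norm{f(\zeta\sigma)-f(\zeta(\sigma a))}.$$
Since $f$ is partially equivariant and $\Gamma$ acts by isometries, $N(\zeta)$ depends only on the shape of $\zeta$.

Let $\rho$ be the transposition of $x_0a$ and $x_1a$. It fixes the entries of $\sigma$ and exchanges two entries of $\sigma a$. Thus $N(z)=\norm{A-B}$ and $N(z\circ\rho)=\norm{A+B}$, and exchangeability gives
$$\EE\norm{A+B}=\EE\norm{A-B}.$$
Therefore
$$\norm u\leq\tfrac12\EE\norm{A+B}=\tfrac12\EE\norm{A-B}\leq\tfrac12\big(\EE\norm{A-u}+\EE\norm{B-u}\big)=\EE\norm{f(y\sigma)-u}.\qedhere$$
\end{proof}

\subsection{The Martingale}

We now iterate Lemma \ref{lem:flip}. The cocycle gives rise to a bounded martingale whose increments are on average as large as its values, and such a martingale can converge only if it is zero.

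\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\iota:E\to V$ be an injective bounded equivariant linear map, where $V$ has the Radon--Nikod\'ym property. Let $c:\Gamma^{n+1}\to E$ be a bounded alternating equivariant cocycle, with $n\geq1$.

Fix a non-empty finite set $S_0\subset\Gamma$. Applying Lemma \ref{lem:flip} repeatedly, we obtain finite sets $S_1,S_2,\dots$ and stationary random maps $y_i:S_i\to S_{i+1}$, which we take to be independent. For $i\leq j$, set
$$Y_{i,j}:=y_{j-1}\circ\dots\circ y_i:S_i\longrightarrow S_j,$$
with $Y_{i,i}=\mathrm{id}$. These maps are stationary by Lemma \ref{lem:basic}. Fix a non-principal ultrafilter $\omega$ on $\N$, and define $c_i:S_i^{n+1}\to E$ by the weak*-limit
$$c_i(\sigma):=\lim_{j\to\omega}\EE\,c(Y_{i,j}\sigma).$$
Each $c_i$ is alternating and bounded by $\norm c_\infty$. It is partially equivariant, by stationarity and the weak*-continuity of the action. Since $y_i$ takes finitely many values and is independent of $Y_{i+1,j}$, we have
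\begin{equation}\label{eq:harmonic}
c_i(\sigma)=\EE\,c_{i+1}(y_i\sigma)\qquad\text{for }\sigma\in S_i^{n+1}.
\end{equation}

We claim that $c_0=0$. Fix $\sigma\in S_0^{n+1}$ and set $M_i:=\iota\big(c_i(Y_{0,i}\sigma)\big)$. By (\ref{eq:harmonic}), this is a uniformly bounded $V$-valued martingale for the filtration in which $\mathcal F_i$ is generated by $y_0,\dots,y_{i-1}$. Conditionally on $\mathcal F_i$, we may apply Lemma \ref{lem:flip} to the map $\iota\circ c_{i+1}$ and the tuple $Y_{0,i}\sigma$. This gives
$$\norm{M_i}\leq\EE\big(\norm{M_{i+1}-M_i}\;\big|\;\mathcal F_i\big).$$
Since $M_0=\EE M_i$, it follows that
$$\norm{M_0}\leq\EE\norm{M_i}\leq\EE\norm{M_{i+1}-M_i}.$$
The right hand side tends to $0$ by Theorem \ref{thm:RNP}. Hence $M_0=0$, and the claim follows from the injectivity of $\iota$.

Next, define $b_{S_0}:S_0^n\to E$ by the weak*-limit
$$b_{S_0}(\tau):=-\lim_{j\to\omega}\EE\,h_{Y_{0,j}}c(\tau).$$
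This map is bounded by $n\norm c_\infty$, and it is partially equivariant because the $Y_{0,j}$ are stationary. By (\ref{eq:prism}), we have $db_{S_0}=c-c_0=c$ on $S_0^{n+1}$.

Finally, take an ultrafilter on the set of non-empty finite subsets of $\Gamma$ that contains $\{S_0:S_0\supset F\}$ for every finite $F$. The pointwise weak*-limit $b$ of the maps $b_{S_0}$ along this ultrafilter is defined on $\Gamma^n$. It is equivariant, and it satisfies $\norm b_\infty\leq n\norm c_\infty$ and $db=c$.
\end{proof}

\section{Explicit Constructions: Proof of Theorem \ref{thm:B}}\label{sec:B}

Fix $G$ and $S$ as in Theorem \ref{thm:B}. By Lemma \ref{lem:basic} we may enlarge $S$, so we assume that $m:=|S|\geq2$.

We will build a finite complex out of $m$-simplices, each having an apex and an opposite face labelled by $S$. Simplices will be glued in two ways. Gluings that involve the apex change the labels by a left translation, and they will give stationarity. Gluings along the opposite face change the labels arbitrarily, and they will give exchangeability. A copy of $G$ is then placed at each apex. The difficulty is to carry out all the gluings in a \emph{finite} complex of negative curvature.

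\subsection{Finite Groups without Short Coset Cycles}

Let $\Pi$ be a group generated by a finite set $A$ of distinct elements of order $2$. For $\alpha\subset A$, let $\Pi[\alpha]$ be the subgroup generated by $\alpha$. We call the left cosets of these subgroups \textbf{standard cosets}.

\begin{defn}
A \textbf{coset cycle} of length $\ell\geq2$ is a family $(h_j,\alpha_j)_{j\in\Z/\ell}$, with $h_j\in\Pi$ and $\alpha_j\subset A$, such that for all $j$,
$$h_{j+1}\in h_j\Pi[\alpha_j]\qquad\text{and}\qquad h_j\Pi[\alpha_{j-1}\cap\alpha_j]\,\cap\,h_{j+1}\Pi[\alpha_j\cap\alpha_{j+1}]=\varnothing.$$
The group $\Pi$ is \textbf{$N$-acyclic} if it has no coset cycle of length at most $N$.
\end{defn}

\begin{thm}[Otto, \cite{Ott12}; see also \cite{Ott18}]\label{thm:Otto}
Let $\Pi'$ be a finite group generated by a set $A$ of elements of order $2$, and let $N\geq2$. Then there is a finite $N$-acyclic group $\Pi$, generated by a copy of $A$ consisting of elements of order $2$, with a homomorphism $\Pi\to\Pi'$ that is the identity on $A$.
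\end{thm}

\begin{lem}\label{lem:cosets}
Suppose that $\Pi$ is $6$-acyclic.
\begin{enumerate}[nosep]
\item For all $\alpha,\beta\subset A$, we have $\Pi[\alpha]\cap\Pi[\beta]=\Pi[\alpha\cap\beta]$.
\item Let $3\leq\ell\leq6$, and let $(C_j)_{j\in\Z/\ell}$ be standard cosets with $C_j\cap C_{j+1}\neq\varnothing$ for all $j$. Then $C_{j-1}\cap C_j\cap C_{j+1}\neq\varnothing$ for some $j$.
\item Finitely many pairwise intersecting standard cosets have a common element.
\end{enumerate}
\end{lem}

\begin{proof}
If $h$ lies in $\Pi[\alpha]\cap\Pi[\beta]$ but not in $\Pi[\alpha\cap\beta]$, then $(1,\alpha),(h,\beta)$ is a coset cycle of length $2$. This proves the first item.

For the second, let $C_j$ be a coset of $\Pi[\alpha_j]$ and choose $h_j\in C_{j-1}\cap C_j$. Then $h_{j+1}\in h_j\Pi[\alpha_j]$, and $h_j\Pi[\alpha_{j-1}\cap\alpha_j]\subset C_{j-1}\cap C_j$. Since $(h_j,\alpha_j)$ is not a coset cycle, some $C_{j-1}\cap C_j$ meets $C_j\cap C_{j+1}$.

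For the third, let $C_1,\dots,C_k$ be pairwise intersecting. Then $C_1\cap C_2$ is a standard coset by the first item, and it meets every other $C_j$ by the second item with $\ell=3$. We conclude by induction on $k$.
\end{proof}

\subsection{A Finite Complex}

Set $I:=\{1,\dots,m\}$. We call the elements of $\{0\}\cup I$ \textbf{colours}. A \textbf{chart} is a bijection $\phi:I\to S$, and $\Phi$ denotes the set of charts.

\begin{defn}
A \textbf{move} is a pair $e=(\{\phi,\psi\},D_e)$, where $\phi\neq\psi$ are charts and $D_e$ is a non-empty set of colours, subject to the following condition:
\begin{equation}\label{eq:move}
\text{if }0\in D_e,\text{ then }\ \phi(i)^{-1}\phi(j)=\psi(i)^{-1}\psi(j)\ \text{ for all }i,j\in D_e\cap I.
\end{equation}
The move $e$ acts on $\Phi$ by exchanging $\phi$ and $\psi$ and fixing all other charts.
\end{defn}

Let $A$ be the finite set of moves. Send each $e\in A$ to the element of $\mathrm{Sym}(\Phi)\times(\Z/2)^A$ formed by its transposition and its basis vector. These elements are distinct and of order $2$. By Theorem \ref{thm:Otto}, applied to the group they generate, there is a finite $6$-acyclic group $\Pi$ generated by $A$ that acts on $\Phi$ on the right, extending the action of the moves. Fix a chart $\phi_\circ$, and put $\phi_h:=\phi_\circ\cdot h$ for $h\in\Pi$.

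For a colour $i$, let $A_i:=\{e\in A:i\in D_e\}$. For $h\in\Pi$, put
$$v_i(h):=\big(i,\,h\,\Pi[A_i]\big).$$
Let $Z$ be the simplicial complex whose vertices are the $v_i(h)$ and whose simplices are the subsets of the sets $\{v_0(h),\dots,v_m(h)\}$. Thus a set of vertices is a simplex exactly when the corresponding cosets have a common element. The vertices of a simplex have distinct colours. Let $C$ be the set of vertices of colour $0$.

\begin{lem}\label{lem:Z}
The complex $Z$ is finite and connected, and it satisfies $(\ast)$.
\end{lem}

\begin{proof}
We have $v_i(he)=v_i(h)$ for $i\in D_e$. Since $D_e\neq\varnothing$ and $A$ generates $\Pi$, the complex is connected. Condition $(\ast)$ is given by items 2 and 3 of Lemma \ref{lem:cosets}.
\end{proof}

\begin{lem}\label{lem:label}
For $i,j\in I$, the element $\phi_h(i)^{-1}\phi_h(j)\in G$ depends only on the vertices $v_0(h)$, $v_i(h)$ and $v_j(h)$.
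\end{lem}

\begin{proof}
If $h$ and $h'$ give the same three vertices, then $h^{-1}h'\in\Pi[A_0\cap A_i\cap A_j]$ by Lemma \ref{lem:cosets}. By (\ref{eq:move}), the function $\phi\mapsto\phi(i)^{-1}\phi(j)$ on $\Phi$ is invariant under every move in $A_0\cap A_i\cap A_j$.
\end{proof}

For $c\in C$, let $L_c$ be the complex whose vertices are the pairs $(g,x)$, with $g\in G$ and $x$ a vertex of $\Lk_Z(c)$, and whose simplices are the subsets of the sets
$$\big\{(g\,\phi_h(i),\,v_i(h)):i\in I\big\},\qquad g\in G,\quad v_0(h)=c.$$
By Lemma \ref{lem:label}, each simplex of $\Lk_Z(c)$ has exactly one lift to $L_c$ through a given lift of one of its vertices. So $L_c\to\Lk_Z(c)$ is a covering, possibly disconnected. The group $G$ acts freely on $L_c$ by left multiplication in the first coordinate, with quotient $\Lk_Z(c)$. By Lemmas \ref{lem:star} and \ref{lem:Z}, the complex $L_c$ and all its links are $7$-large.

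\subsection{The Overgroup}

\begin{prop}\label{prop:X}
There are a group $P$ acting on a $7$-systolic complex $X$, and a $P$-invariant simplicial map $p:X\to Z$ that is injective on each simplex, with the following properties.
\begin{enumerate}[nosep]
\item Two simplices of $X$ with the same image lie in the same $P$-orbit.
\item A vertex that does not lie above $C$ has trivial stabilizer and finitely many neighbours.
\item For each $c\in C$ there are a vertex $\tilde c$ above $c$, an isomorphism $j_c$ from $G$ onto the stabilizer of $\tilde c$, and a $j_c$-equivariant isomorphism $\lambda_c:L_c\to\Lk_X(\tilde c)$ such that $p(\lambda_c(g,x))=x$.
\end{enumerate}
\end{prop}

\begin{proof}
The action of $G$ on the cone over $L_c$ defines a complex of groups over the closed star of $c$ in $Z$. Its local group is $G$ at $c$ and is trivial at all other simplices. In particular, non-trivial twisting elements occur only for chains of simplices that end at $c$. No simplex of $Z$ contains two vertices of $C$. So these complexes of groups extend, by trivial data, to a complex of groups over $Z$.

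The local development at $c\in C$ is the cone over $L_c$. At any other simplex the local group is trivial, and the link in the local development is the link in $Z$. All these links are $7$-large, so the complex of groups is developable by Theorem \ref{thm:JS}.

Let $P$ be its fundamental group, and let $p:X\to Z$ be its simply connected development. The stars in $X$ are equivariantly isomorphic to the local developments (\cite{BH99}, Sections III.$\mathcal C$.3 and III.$\mathcal C$.4), which gives the three properties. It remains to note that $X$ is a simplicial complex. Two cells of positive dimension with the same vertices have the same image in $Z$. They share a vertex that does not lie above $C$, and $p$ is an isomorphism on the star of that vertex. So the two cells coincide.
\end{proof}

\begin{lem}\label{lem:relhyp}
The group $P$ is finitely generated and hyperbolic relative to the subgroups $j_c(G)$, $c\in C$. If $G$ is torsion-free, then so is $P$.
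\end{lem}

\begin{proof}
The graph $X^{(1)}$ is connected, and it is hyperbolic by Theorem \ref{thm:JS}. The group $P$ acts on it with finitely many orbits of edges. Every edge has an endpoint that does not lie above $C$, so edge stabilizers are trivial. The non-trivial vertex stabilizers are the conjugates of the $j_c(G)$. In particular, $P$ is finitely generated. By Bowditch's definition of relative hyperbolicity (\cite{Bow12}, Definition 2), it suffices to show that $X^{(1)}$ is \emph{fine}, that is, that each edge lies in only finitely many embedded cycles of each length $\ell$.

We argue by induction on $\ell$. The case $\ell=3$ holds because each edge has an endpoint with finitely many neighbours. Let $\gamma$ be an embedded cycle of length $\ell>3$ through a given edge. By Theorem \ref{thm:JS}, there are vertices $u,v$ of $\gamma$ with $d(u,v)<d_\gamma(u,v)$, where $d_\gamma$ is the distance along $\gamma$. Choose such a pair with $d(u,v)$ minimal. By minimality, a geodesic from $u$ to $v$ has no interior vertex on $\gamma$. It therefore divides $\gamma$ into two shorter embedded cycles $\gamma_1$ and $\gamma_2$ with a common edge, where $\gamma_1$ contains the given edge. By induction there are finitely many possibilities for $\gamma_1$, hence for $\gamma_2$, and hence for $\gamma$.

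Finally, $X$ is contractible and finite-dimensional, so an element of $P$ of prime order stabilizes a simplex. It then fixes the vertices of this simplex, since $p$ is $P$-invariant and injective on simplices. This is impossible if $G$ is torsion-free.
\end{proof}

Fix $c_0\in C$ and identify $G$ with $j_{c_0}(G)$. We identify the other copies of $G$ with this one by forming the multiple HNN extension
$$H:=\big\langle\,P,\ t_c\ (c\in C)\ \big|\ t_{c_0}=1,\ \ t_c\,j_c(g)\,t_c^{-1}=g\ \ (g\in G,\ c\in C)\,\big\rangle.$$
An HNN extension that conjugates one finitely generated peripheral subgroup onto a different one is hyperbolic relative to the peripheral subgroups other than the first (\cite{Dah03}, Theorem 0.1; \cite{Osi06b}, Theorem 1.2). Applying this $|C|-1$ times, we see that $H$ is hyperbolic relative to $G$. The group $H$ is finitely generated, and it is torsion-free if $P$ is.

\subsection{The Shuffle}

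The group $P$ acts freely on the set of vertices of $X$ that do not lie above $C$. Choose a $P$-equivariant map $\beta$ from this set to $P$. For $c\in C$ and a vertex $x$ of $\Lk_Z(c)$, put $w(c,x):=t_c\,\beta(\lambda_c(1,x))\in H$. By equivariance and the relations of $H$,
\begin{equation}\label{eq:w}
t_c\,\beta(\lambda_c(g,x))=g\,w(c,x)\qquad\text{for all }g\in G.
\end{equation}
For $h\in\Pi$, define $y_h:S\to H$ by
$$y_h(\phi_h(i)):=\phi_h(i)\;w\big(v_0(h),v_i(h)\big),\qquad i\in I.$$
The following proposition completes the proof of Theorem \ref{thm:B}.

\begin{prop}
If $h$ is uniformly distributed in $\Pi$, then $y_h$ is a shuffle of $S$ in $H$.
\end{prop}

\begin{proof}
Both properties come from the same observation. Let $\rho\neq\mathrm{id}$ be a permutation of $S$. Suppose that for each chart $\phi$ we are given a set of colours $D(\phi)$ such that $e(\phi):=(\{\phi,\rho\circ\phi\},D(\phi))$ is a move. For $h\in\Pi$, put $h':=h\,e(\phi_h)$. Then
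\begin{equation}\label{eq:hprime}
\phi_{h'}=\rho\circ\phi_h\qquad\text{and}\qquad v_i(h')=v_i(h)\ \text{ for }i\in D(\phi_h).
\end{equation}
From $h'$ we recover $\phi_h=\rho^{-1}\circ\phi_{h'}$, and hence $h$. So $h\mapsto h'$ is a bijection of $\Pi$, and $h'$ is also uniformly distributed.

\medbreak
\emph{Stationarity.} Let $g\in H$ and $F\subset S$ satisfy $gF\subset S$. We may assume that $g\neq1$ and $F\neq\varnothing$, and then $g\in G$. Extend the map $x\mapsto gx$ on $F$ to a permutation $\rho$ of $S$, which is not the identity. Take $D(\phi):=\{0\}\cup\phi^{-1}(F)$. Condition (\ref{eq:move}) holds because $\rho$ is a left translation on $F$.

Let $x=\phi_h(i)\in F$. By (\ref{eq:hprime}), we have $\phi_{h'}(i)=gx$, $v_0(h')=v_0(h)$ and $v_i(h')=v_i(h)$. Hence
$$y_{h'}(gx)=gx\;w\big(v_0(h),v_i(h)\big)=g\,y_h(x).$$
This holds for all $x\in F$ simultaneously, and $h'$ has the law of $h$. So $y_h$ is stationary.

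\medbreak
\emph{Exchangeability.} Let $\rho\neq\mathrm{id}$ be any permutation of $S$, and take $D(\phi):=I$. Condition (\ref{eq:move}) is now empty. Write $c:=v_0(h)$ and $c':=v_0(h')$. By (\ref{eq:hprime}), the two simplices
$$\big\{\lambda_c(\phi_h(i),v_i(h)):i\in I\big\}\qquad\text{and}\qquad\big\{\lambda_{c'}(\phi_{h'}(i),v_i(h')):i\in I\big\}$$
of $X$ have the same image in $Z$. By Proposition \ref{prop:X}, some $\gamma\in P$ sends the first to the second. It respects the index $i$, because $p$ is $P$-invariant. Applying $\beta$ and using (\ref{eq:w}), we get
$$y_{h'}\big(\rho(\phi_h(i))\big)=y_{h'}(\phi_{h'}(i))=t_{c'}\gamma\,t_c^{-1}\;y_h(\phi_h(i))\qquad\text{for all }i\in I.$$
Thus $y_{h'}\circ\rho$ and $y_h$ have the same shape. Since $h'$ has the law of $h$, the map $y_h$ is exchangeable.
\end{proof}

\section{Limits of Hyperbolic Groups}\label{sec:limits}

\subsection{Proof of Theorem \ref{thm:C} and the Main Theorem}

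We use the torsion-free case of Ol'shanskii's theorem. Here $C_L(a)$ denotes the centralizer of $a$ in $L$.

\begin{thm}[\cite{Ols93}, Theorem 2; see also \cite{Min05}, Theorem 1]\label{thm:Ols}
Let $L$ be a torsion-free hyperbolic group, let $L_1,\dots,L_k$ be non-cyclic subgroups, where $k\geq1$, and let $B\subset L$ be finite. Then there is a surjection $f$ from $L$ onto a non-cyclic torsion-free hyperbolic group $\bar L$ such that $f$ is injective on $B$, $f(L_j)=\bar L$ for all $j$, and $C_{\bar L}(f(a))=f(C_L(a))$ for all $a\in B$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Fix a finite generating set of $G_0:=G$. Its images will define the balls in all quotients of $G$. Choose $r\geq2$ such that $M$ lies in the ball of radius $r$. Enumerate the pairs of elements of $G$ as $(u_i,u_i')_{i\geq0}$, and the countably many non-cyclic torsion-free hyperbolic groups as $(K_i)_{i\geq0}$.

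Suppose that $G_i$ has been constructed. Let $S_i\subset G_i$ be the ball of radius $r+i$, and let $B_i:=S_iS_i^{-1}$ be the ball of radius $2(r+i)$. By Theorem \ref{thm:B}, the set $S_i$ has a shuffle in a torsion-free group $H_i$ that is hyperbolic relative to $G_i$. The group $H_i$ is hyperbolic, and $G_i$ is malnormal in it (\cite{Osi06a}, Corollary 2.41 and Proposition 2.36).

Apply Theorem \ref{thm:Ols} to the free product $H_i*K_i$ and the set $B_i$. As subgroups, take $G_i$ and $K_i$, together with the subgroup of $G_i$ generated by the images of $u_i$ and $u_i'$ if it is not cyclic. Let $G_{i+1}$ be the resulting quotient. The map $G_i\to G_{i+1}$ is onto, and it is injective on $B_i$.

Let $\Gamma$ be the direct limit. Since the radii increase, $G_i\to\Gamma$ is injective on $B_i$ for every $i$. This gives item 1. Item 4 holds because $K_i$ surjects onto $G_{i+1}$.

The homomorphism $H_i\to G_{i+1}\to\Gamma$ is injective on $S_iS_i^{-1}$, and it sends $S_i$ onto the ball of radius $r+i$. By Lemma \ref{lem:basic}, this ball and all its non-empty subsets have shuffles in $\Gamma$. This gives item 2.

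It remains to prove item 3. The group $\Gamma$ is torsion-free, being a direct limit of torsion-free groups. It is non-abelian, because $B_0$ contains a non-trivial commutator of two generators. If the images of $u_i$ and $u_i'$ in $\Gamma$ do not commute, then their images in $G_i$ generate a non-cyclic subgroup. They therefore generate $G_{i+1}$, and hence $\Gamma$. So every proper subgroup of $\Gamma$ is abelian.

Let $a\in\Gamma$ be non-trivial, and lift it to some $a_i\in B_i$. For $j\geq i$, the image $a_j$ of $a_i$ in $G_j$ lies in $B_j$. Since $G_j$ is malnormal in $H_j*K_j$, Theorem \ref{thm:Ols} shows that $C_{G_j}(a_j)$ maps onto $C_{G_{j+1}}(a_{j+1})$. A commutation relation in $\Gamma$ already holds in some $G_j$, so $C_\Gamma(a)$ is the image of the cyclic group $C_{G_i}(a_i)$. It follows that abelian subgroups of $\Gamma$ are cyclic, and hence so are all proper subgroups.

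Finally, a non-trivial proper normal subgroup would be infinite cyclic, and its centralizer would be cyclic of index at most $2$. Then $\Gamma$ would be torsion-free and virtually cyclic, and hence cyclic. This is a contradiction, so $\Gamma$ is simple.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Gamma$ be given by Theorem \ref{thm:C}. It is generated by any two non-commuting elements. It has property (T), because it is a quotient of a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. The vanishing follows from Theorems \ref{thm:A} and \ref{thm:RNP}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $U_r$ be the set of groups in $\overline{\mathcal H}_k$ in which the ball of radius $r$ has a shuffle. We claim that $U_r$ is open. A shuffle $y$ of this ball takes values in some ball of radius $R\geq r$. In the definition of stationarity, only elements $g$ of length at most $2r$ matter. The shape of $y$ is determined by the elements $y(x)^{-1}y(x')$. So the fact that $y$ is a shuffle depends only on which words of length at most $3R$ are equal, and the same words define a shuffle in every sufficiently close marked group.

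By Lemma \ref{lem:basic}, the groups with the shuffle property form the $G_\delta$ set $\bigcap_rU_r$. The groups given by Theorem \ref{thm:C} lie in $\overline{\mathcal H}_k$, since they are limits of the $G_i$. They approximate any given non-cyclic torsion-free hyperbolic group as $M$ grows. So $\bigcap_rU_r$ is dense. Every group in $\overline{\mathcal H}_k$ is torsion-free and non-abelian, hence infinite, and Theorem \ref{thm:A} applies.
\end{proof}

\subsection{Two Consequences}

Let $\Gamma$ be a group given by Theorem \ref{thm:C}.

\begin{cor}\label{cor:ME}
Let $\Lambda$ be a subgroup of $\Gamma$, or a countable group measure equivalent to $\Gamma$. Then $\Hb^n(\Lambda,E)=0$ for all $n\geq1$ and all separable dual $\Lambda$-modules $E$.
\end{cor}

\begin{proof}
Proper subgroups are cyclic, so Johnson's theorem applies to them. Now let $\Sigma$ be a measure equivalence coupling of $\Gamma$ and $\Lambda$. In every degree, $\Hb^n(\Lambda,E)$ embeds in $\Hb^n(\Gamma,L^\infty(\Sigma,E)^\Lambda)$ (\cite{MS06}, Section 4). The dual $\Gamma$-module $L^\infty(\Sigma,E)^\Lambda$ injects equivariantly into the module of $\Lambda$-equivariant maps that are square-integrable on a fundamental domain for $\Lambda$. It is thus a Radon--Nikod\'ym module by Theorem \ref{thm:RNP}, and Theorem \ref{thm:A} applies.
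\end{proof}

A \textbf{quasi-cocycle} for a unitary representation $\pi$ is a map $q$ such that $q(gh)-q(g)-\pi(g)q(h)$ is bounded. A group has \textbf{property (TT)} if all its quasi-cocycles for all unitary representations are bounded (\cite{Mon01}). Shalom proved that every countable group with property (T) is a quotient of a finitely presented group with property (T) (\cite{Sha00}).

\begin{cor}\label{cor:TT}
The group $\Gamma$ has property $(TT)$, but it is not a quotient of any finitely presented group with property $(TT)$.
\end{cor}

\begin{proof}
Since $\Hb^2(\Gamma,\pi)=0$, every quasi-cocycle is at bounded distance from a cocycle. Cocycles are bounded by property (T), so $\Gamma$ has property (TT).

A surjection from a finitely presented group onto $\Gamma$ lifts to a surjection onto $G_i$ for all large $i$. The hyperbolic group $G_i$ has an unbounded quasimorphism (\cite{EF97}), and its pullback is an unbounded quasi-cocycle for the trivial representation.
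\end{proof}

\end{document}
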